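\documentclass[11pt]{amsart}
\usepackage[top=1in, bottom=1in, left=1.1in, right=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
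\newcommand{\arc}{\mathrm{arc}}
\newcommand{\perfd}{\mathrm{perfd}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dlog}{d\!\log}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\CM}{Cohen-Macaulay}

\begin{document}

\title{Test ideals equal multiplier ideals at large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Test ideals coming from perfectoid big \CM\ algebras are the mixed characteristic counterpart of multiplier ideals. In this paper, we prove that the two are equal for every exponent, provided that the singularity has a log resolution over the Witt vectors and that $p\ge d+2$, where $d$ is the relative dimension. For a scheme of finite type over $\Z$, they therefore agree for all exponents at once at all but finitely many primes. This is the mixed characteristic form of a conjecture of Musta\c{t}\u{a} and Srinivas, and no ordinarity hypothesis is needed. We also prove that Du Bois singularities are lim-perfectoid pure at all but finitely many primes, and deduce that log canonical local complete intersections are perfectoid pure at all but finitely many primes.
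\end{abstract}

\section{Introduction}

Test ideals come from tight closure theory \cite{HH90}, and they owe much of their importance to their relationship with multiplier ideals. If $\fa$ is an ideal on a smooth complex variety and $t$ is fixed, then $\cJ(\fa^t)$ reduces to $\tau(\fa^t)$ modulo all large primes \cite{HY03,Tak04}. The primes that must be discarded depend on $t$, and this cannot be avoided. For instance, the log canonical threshold of $x^2+y^3$ is $5/6$, while its F-pure threshold is smaller for every $p\equiv 5 \bmod 6$. Musta\c{t}\u{a} and Srinivas conjectured that a dense set of primes works for all $t$ at once. Their conjecture is equivalent to the weak ordinarity conjecture \cite{MSr11,Mus12}, and so is the prediction that Du Bois singularities have dense F-injective type \cite{BST17}. These problems remain open.

In mixed characteristic, big \CM\ algebras take the place of Frobenius. P\'erez and R.G.\ \cite{PR21} attached a test ideal to the closure operation given by any big \CM\ module, identified it with a trace ideal, and proposed such ideals as a characteristic-free way to classify singularities. Ma and Schwede \cite{MS21} defined test ideals of pairs using perfectoid big \CM\ algebras. One would like to know that these ideals measure the same singularities as multiplier ideals do. They are contained in multiplier ideals \cite{MS21,BMP23}, and for schemes of finite type over a discrete valuation ring the two agree, up to perturbation, after inverting $p$ \cite{BMP24a}. Neither fact determines the test ideal at a point of characteristic $p$. Lower bounds at such points have come from the special fiber, which gives primes depending on $t$, and from computations for particular classes of rings. The closest results are those of Yoshikawa on quasi-F-split complete intersections and on Calabi-Yau and Fano hypersurfaces \cite{Yos25a,Yos25b,Yos26}. See also \cite{CPQ25,TY26,Yam26,CFM26}.

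We prove that in mixed characteristic the comparison holds for all exponents at every large prime.

\begin{theorem}\label{introA}
Let $X$ be a normal integral scheme, $\Delta$ an effective $\Q$-divisor with $K_X+\Delta$ $\Q$-Cartier, and $\fa$ a nonzero ideal. For a closed point $x$ of residue characteristic $p>0$, put $R=\widehat{\cO}_{X,x}$. The equality
\[\tau_B(R,\Delta,\fa^t)=\cJ(X,\Delta,\fa^t)R\]
holds for every $t\ge0$ and every perfectoid big \CM\ $R^+$-algebra $B$ in each of the following cases.
\begin{enumerate}
\item $X$ is flat, of finite type and of relative dimension $d$ over $W(k)$ with $k$ perfect, the triple has a log resolution over $W(k)$, and $p\ge d+2$. (Theorem \ref{main})
\item $X$ is flat and of finite type over $\Z$, and $p$ lies outside a finite set depending only on $(X,\Delta,\fa)$. (Corollary \ref{almostall})
\end{enumerate}
\end{theorem}

In particular, the test ideal is independent of $B$ in these cases, and no perturbation is required. Our results on the classification of singularities are the following.

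\begin{theorem}\label{introB}
\leavevmode
\begin{enumerate}
\item In the setting of Theorem \ref{introA} with $\Delta=0$, the test ideal of the closure operation $\cl_B$ is the multiplier ideal $\cJ(X)R$. So $\cl_B$ is trivial if and only if $X$ is klt at $x$. (Corollary \ref{klt})
\item The plus-pure threshold of a polynomial over $\Z$ equals its log canonical threshold for all but finitely many $p$. (Corollary \ref{ppt})
\item If $R$ is a finitely generated flat $\Z$-algebra and $R\otimes\Q$ is Du Bois, then the $p$-adic completion of $R$ is lim-perfectoid pure for all but finitely many $p$. (Theorem \ref{dubois})
\item If $R\otimes \Q$ is moreover a local complete intersection, then this completion is perfectoid pure for all but finitely many $p$. (Corollary \ref{lci})
\end{enumerate}
\end{theorem}

These results do not imply the conjectures in characteristic $p$. We also do not prove perfectoid purity for log canonical singularities that are not local complete intersections (Question \ref{qlc}).

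The proof of Theorem \ref{introA} uses the trace ideal description of the test ideal. Given a $d$-form $\omega$ on a resolution, we need a map $B\to\omega_R$ sending $1$ to $\omega$. We attach to $\omega$ a class in perfectoid cohomology. The class vanishes on the exceptional divisor, so it descends to $X$, where it gives a linear functional on a perfectoid cover of $R$. This functional recovers $\omega$ up to the factor $(\zeta_p-1)^d$. If $p\ge d+2$, that factor is not divisible by $p$, so it can be removed without leaving $R$.

The bounded loss by powers of $\zeta_p-1$ is a basic feature of integral Hodge-Tate theory \cite{Fal88,BMS18}. We describe the class using the torsor of lifts of \cite{AGT16}, and we take cup products as in \cite{DI87}. The idea of studying test ideals through $p$-adic Hodge theory comes from \cite{Bha20,BMP24a}, and the perfectoid cover that we use was applied to test ideals in \cite{CLM22}.

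Throughout the paper, $k$ is a perfect field of characteristic $p>0$ and $W=W(k)$. All exponents are rational, and $d\ge1$.

\section{Preliminaries}

In this section we recall the test ideals that we study and the facts about perfectoid rings that we need.

\subsection{Test Ideals and Trace Ideals}

Let $(R,\m)$ be a complete normal local domain of mixed characteristic and dimension $d+1$, with canonical module $\omega_R$ and absolute integral closure $R^+$. A \emph{perfectoid big \CM\ $R^+$-algebra} is an $R^+$-algebra that is perfectoid in the sense of \cite[Definition 3.5]{BMS18} and balanced big \CM\ over $R$. This notion does not change if $R$ is replaced by a finite extension inside $R^+$ \cite[Corollary 4.6]{Die07}.

\begin{theorem}\label{known}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item \cite{Bha20,BMP23} The $p$-adic completion $\widehat{R^+}$ is a perfectoid big \CM\ $R^+$-algebra. If $S\subseteq R^+$ is finite over $R$ and $V\to\Spec S$ is proper and birational with $V$ integral, then $S\to\widehat{R^+}$ factors through $R\Gamma(V,\cO_V)$ in $D(S)$.
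\item \cite[Theorem 4.9]{MS21} Any set of perfectoid big \CM\ $R^+$-algebras admits $R^+$-algebra maps to a single perfectoid big \CM\ $R^+$-algebra.
\end{enumerate}
\end{theorem}

Fix such an algebra $B$. For $b\in R^+$, put
\[\tau_B(\omega_R,b)=\{\phi(b)\mid \phi\in\Hom_R(B,\omega_R)\}.\]
The next lemma is the pointed form of the equality between test ideals and trace ideals in \cite{PR21}.

\begin{lemma}\label{dual}
An element of $\omega_R$ lies in $\tau_B(\omega_R,b)$ if and only if it pairs to zero, under local duality, with the kernel of $b\colon H^{d+1}_\m(R)\to H^{d+1}_\m(B)$.
\end{lemma}

\begin{proof}
We have $H^{d+1}_\m(B)=B\otimes H^{d+1}_\m(R)$. So the Matlis dual of this map is the evaluation at $b$, from $\Hom_R(B,\omega_R)$ to $\omega_R$. The result follows since Matlis duality is exact.
\end{proof}

\begin{definition}\label{pairs}
Let $\Delta\ge0$ be a $\Q$-divisor with $K_R+\Delta$ $\Q$-Cartier, and let $\fa\ne0$ be an ideal. Choose $K_R\ge0$, identify $\omega_R$ with $R(K_R)$, and write $m(K_R+\Delta)=\dv(f)$. We set
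\[\tau_B(R,\Delta,\fa^t)=\sum_a\tau_B(\omega_R,f^{1/m}a),\]
where $a$ runs over the elements of $R^+$ such that $a^n\in\overline{\fa^{nt}R^+}$ for some $n\ge1$ with $nt\in\Z$.
\end{definition}

If $\fa=(g)$ is principal, this is $\tau_B(\omega_R,f^{1/m}g^t)$, the test ideal of the pair $(R,\Delta+t\dv(g))$ defined in \cite{MS21}. Several variants are in use for ideals that are not principal.

\begin{remark}\label{traceideal}
Suppose that $\Delta=0$ and $\fa=R$. At each height one prime, $f^{1/m}$ is a unit of the localization of $R^+$ times the inverse of a generator of $\omega_R$. Since $R$ and $\omega_R$ are reflexive, $\phi\mapsto\phi(f^{1/m}\,\cdot)$ is a bijection $\Hom_R(B,\omega_R)\to\Hom_R(B,R)$. Hence our ideal is the trace ideal of $B$. By \cite[Section 3]{PR21}, it equals the test ideal $\tau_B(R)$ of the closure operation $\cl_B$, and it is $R$ if and only if $\cl_B$ is trivial.
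\end{remark}

\subsection{Arc Cohomology}

Let $\Lambda$ be the $p$-adic completion of $W[\zeta_{p^\infty}]$, with maximal ideal $\m_\Lambda$ and valuation $v$ normalized by $v(p)=1$. Put $\varpi=\zeta_p-1$, so that $v(\varpi)=1/(p-1)$. Since $\Lambda$ is the completion of a free $W$-module, we have:
\begin{equation}\label{functional}
\text{if $\lambda\in\Lambda$ and $v(\lambda)<1$, then some $W$-linear map $\Lambda\to W$ sends $\lambda$ to $1$.}
\end{equation}

We work with sheaves on perfectoid $\Lambda$-algebras for the $p$-complete arc topology of \cite[Section 8]{BS22}. For a quasi-compact separated $W$-scheme $S$, let $h_S$ be the sheaf associated to $P\mapsto\Hom_W(\Spec P,S)$. Let $\bO$ be the functor $P\mapsto P$. We write $R\Gamma_\arc(S)$ and $H^i_\arc(S)$ for the cohomology of $h_S$ with coefficients in $\bO$. We use the following facts.

\begin{enumerate}[label=(A\arabic*)]
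\item $\bO$ is a sheaf with no higher cohomology on any $P$. Every $P$ is covered by a product of $p$-complete absolutely integrally closed valuation rings of rank at most one \cite[Remark 8.9, Proposition 8.10]{BS22}. In particular, a section of $\bO$ is zero if it is zero at all points with values in such valuation rings.
\item An integral algebra $S$ over a perfectoid ring has an initial perfectoid $S$-algebra $S_\perfd$ \cite[Theorem 10.11]{BS22}.
\item If $\pi\colon Y\to X$ is a proper map of Noetherian $W$-schemes that is an isomorphism over the complement of a closed subscheme $Z$, then the following sequence is exact:
\[H^i_\arc(X)\to H^i_\arc(Y)\oplus H^i_\arc(Z)\to H^i_\arc(\pi^{-1}Z).\]
\end{enumerate}
The last statement is the usual excision for abstract blowup squares (compare \cite[Corollary 8.12]{BS22}). Indeed, a point of $X$ with values in a valuation ring either lies in $Z$ or lifts uniquely to $Y$. So by (A1), $h_X$ is the pushout of $h_Y$ and $h_Z$ along the monomorphism $h_{\pi^{-1}Z}\to h_Y$, and (A3) is part of the Mayer-Vietoris sequence.

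Suppose that a group $\Gamma$ acts on a perfectoid $\Lambda$-algebra $P$ and fixes a map $\Spec P\to S$. Restriction to the bar construction of this action gives, by (A1), a natural map
\[e_P\colon H^i_\arc(S)\to H^i(\Gamma,P).\]
If $c$ is a \v{C}ech cocycle for a cover $\mathcal U\to h_S$, and the given point of $S$ lifts to $u\in\mathcal U(P)$, then $e_P(c)$ is represented by the homogeneous cocycle $c(\gamma_0u,\dots,\gamma_iu)$.

We only use $\Gamma=\Z^n$. We write $\chi_1,\dots,\chi_n\in H^1(\Gamma,\Z)$ for the coordinate functions. For any $\Gamma$-module $M$, the group $H^n(\Gamma,M)$ is the module of coinvariants $M_\Gamma$, and for invariant $h\in M$ the class $h\,\chi_1\cup\dots\cup\chi_n$ corresponds to $\pm h$.

\section{Differential Forms and Trace Ideals}

In this section we prove that top degree forms on a resolution lie in the test module. This is the key step toward Theorem \ref{introA}.

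\subsection{The Class of a Form}

Put $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)\in\Lambda^\flat$ and $\xi=([\epsilon]-1)/([\epsilon^{1/p}]-1)$. For every perfectoid $\Lambda$-algebra $P$, the element $\xi$ is a non-zerodivisor generating the kernel of $W(P^\flat)\to P$ \cite[Section 3]{BMS18}. Hence the $W$-algebra
\[\tilde P=W(P^\flat)/\xi^2\]
is a square-zero extension of $P$ by $\xi\tilde P$, which we identify with $P$ using $\xi$. Since $[\epsilon^{1/p}]-1$ maps to $\varpi$, we have
\begin{equation}\label{epsilon}
[\epsilon]^n=1+n\varpi\xi\quad\text{in $\tilde P$, for all $n\in\Z$.}
\end{equation}

Let $Y$ be smooth over $W$. Given $q\colon\Spec P\to Y$, the lifts of $q$ to a $W$-morphism $\Spec\tilde P\to Y$ form a torsor under $q^*T_{Y/W}$. As $P$ varies we get a torsor $\mathcal L_Y$ on $h_Y$, with a class $\kappa\in H^1(h_Y,T_{Y/W}\otimes\bO)$.

\begin{definition}
For $\omega\in H^0(Y,\Omega^i_{Y/W})$, viewed as an alternating form on $T_{Y/W}$, we put
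\[[\omega]=\omega(\kappa\cup\dots\cup\kappa)\in H^i_\arc(Y).\]
\end{definition}

Here is an explicit cocycle for this class. Cover the special fiber $Y_k$ by finitely many affine opens $U\subseteq Y$, each with \'etale coordinates $y_1,\dots,y_d$. Let $U_\infty\to U$ be obtained by adjoining compatible $p$-power roots of the $y_j$. The disjoint union $\mathcal U$ of the sheaves $h_{U_\infty}$ covers $h_Y$. A $P$-point $u$ of $U_\infty$ is a point of $U$ together with elements $y_j^\flat\in P^\flat$ lying over the $y_j$. By \'etaleness it has a unique lift $\ell(u)$ sending each $y_j$ to $[y_j^\flat]$. Up to sign, $[\omega]$ is represented by
\begin{equation}\label{cocycle}
(u_0,\dots,u_i)\mapsto\omega\big(\ell(u_1)-\ell(u_0),\dots,\ell(u_i)-\ell(u_{i-1})\big).
\end{equation}

We call $E=\sum E_j$ a \emph{relative snc divisor} if every intersection of the $E_j$ is empty or smooth over $W$ of the expected codimension.

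\begin{lemma}\label{vanish}
Let $Y$ be smooth over $W$ of relative dimension $d$, and let $E$ be a relative snc divisor. For every $\omega\in H^0(Y,\Omega^d_{Y/W})$, the class $[\omega]$ restricts to zero in $H^d_\arc(E)$.
\end{lemma}

\begin{proof}
Choose the charts so that each $E_j\cap U$ is empty or is defined by one of the coordinates. We show that the cocycle \eqref{cocycle} vanishes identically over $E$. By (A1), we may take $u_0,\dots,u_d$ to have values in a valuation ring $V$ and to lie over one $V$-point of $E$. As $V$ is a domain, this point lies in some $E_j$.

In each chart, the coordinate $y$ defining $E_j$ maps to $0$ in $V$. So $y^\flat=0$, and each lift $\ell(u_i)$ factors through $E_j$. The $d$ differences in \eqref{cocycle} therefore lie in $T_{E_j/W}\otimes V$, which has rank $d-1$. The alternating form $\omega$ vanishes on them.
\end{proof}

\begin{lemma}\label{local}
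Let $U$ be a smooth $W$-scheme with \'etale coordinates $y_1,\dots,y_n$ that are units, and let $u$ be a $P$-point of $U_\infty$. Suppose that $\Gamma=\Z^n$ acts on the $\Lambda$-algebra $P$, fixes the map to $U$, and satisfies $\gamma(y_j^\flat)=\epsilon^{\chi_j(\gamma)}y_j^\flat$. Then for $h\in\cO(U)$,
\[e_P\big([h\,\dlog y_{j_1}\wedge\dots\wedge\dlog y_{j_i}]\big)=\pm\, i!\,\varpi^i\,h\,\chi_{j_1}\cup\dots\cup\chi_{j_i}.\]
\end{lemma}

\begin{proof}
By \eqref{epsilon}, the lift $\ell(\gamma u)$ sends $y_j$ to $(1+\chi_j(\gamma)\varpi\xi)[y_j^\flat]$. Hence
\[(\dlog y_j)\big(\ell(\gamma'u)-\ell(\gamma u)\big)=\varpi\big(\chi_j(\gamma')-\chi_j(\gamma)\big).\]
Substitute this in \eqref{cocycle} and expand the determinant. We obtain $\varpi^ih$ times the signed sum of the cup products of $\chi_{j_1},\dots,\chi_{j_i}$ in all $i!$ orders. These terms are equal by graded commutativity.
\end{proof}

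\subsection{From Classes to Linear Maps}

\begin{setup}\label{setup}
Let $X$ be a normal integral affine scheme, flat, of finite type and of relative dimension $d$ over $W$. Let $\pi\colon Y\to X$ be proper and birational, with $Y$ smooth over $W$. Assume that $\pi$ is an isomorphism over the complement of a closed set $Z$, and that $\pi^{-1}(Z)$ is contained in a relative snc divisor $E$. Let $x$ be a closed point of $X_k$ and $R=\widehat\cO_{X,x}$.
\end{setup}

As $X$ is normal, $\pi$ is an isomorphism over its points of codimension one. As $E$ contains no component of $Y_k$, the generic points of $X_k$ lie outside $Z$. Thus $X$ is smooth over $W$ in codimension one, and $X_k$ is reduced. We take for $\omega_X$ the reflexive hull of $\Omega^d_{X/W}$, so that $H^0(Y,\Omega^d_{Y/W})$ is contained in $\omega_R=\omega_X\otimes R$.

\begin{lemma}\label{noether}
There are $z_1,\dots,z_d\in\cO_{X,x}$ such that $R$ is a finite extension of $A=W[[z_1,\dots,z_d]]$, with the following property. For some open $U\subseteq X\setminus Z$ and some $g\in A\setminus pA$, the functions $y_j=1+z_j$ are units and \'etale coordinates on $U$, the ring $R[1/g]$ is \'etale over $A[1/g]$, and $\Spec R[1/g]$ maps into $U$.
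\end{lemma}

\begin{proof}
Let $a_1,\dots,a_d$ be a system of parameters of the reduced ring $C=\cO_{X_k,x}$. Its total ring of fractions is a product of function fields of dimension $d$ over the perfect field $k$. Choose $b_1,\dots,b_d$ in this product whose differentials form a basis on each factor. After multiplying by the $p$th power of a suitable non-zerodivisor, we may assume that $b_j\in\m_C(a_1^p,\dots,a_d^p)$. By Nakayama's lemma the elements $a_j^p+b_j$ form a system of parameters, and their differentials are the $db_j$. Let $z_j$ lift $a_j^p+b_j$.

Then $R$ is finite over $A$. The map from a neighborhood of $x$ to $\mathbb A^d_W$ given by the $z_j$ is quasi-finite at $x$, and it is \'etale at the generic points of $X_k$ through $x$. Choose $U$ as in the statement containing these points. Since $\Spec R$ is open in the base change of this map to $A$, it is \'etale over $A$ on the preimage of $U$. That preimage contains every prime over $pA$. So the image of its complement is a closed subset of $\Spec A$ missing $pA$, and this gives $g$.
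\end{proof}

Fix these choices. Under the isomorphism $\omega_R\cong\Hom_A(R,A)$ given by the trace of forms,
\begin{equation}\label{traceform}
\omega=h\,\dlog y_1\wedge\dots\wedge\dlog y_d\quad\text{corresponds to}\quad r\mapsto\Tr_{R/A}(rh).
\end{equation}

Let $A_n=A[\zeta_{p^n},y_1^{1/p^n},\dots,y_d^{1/p^n}]$, which is a regular local ring, and let $A_\infty$ be the $p$-adic completion of $\bigcup_nA_n$. This ring is $p$-torsion free, and modulo $p$ it is the tensor product over $k$ of $\Lambda/p$ with the perfection of $k[[z_1,\dots,z_d]]$. Hence it is perfectoid.

Let $A_\Lambda$ be the $p$-adic completion of $A\otimes_W\Lambda$. As an $A_\Lambda$-module, $A_\infty$ is the completed free module on the monomials $y^\alpha$ with $\alpha\in(\Z[1/p]\cap[0,1))^d$. Let $\pr\colon A_\infty\to A_\Lambda$ be the coefficient of $y^0$. The group $\Gamma=\Z^d$ acts on $A_\infty$ over $A_\Lambda$ by
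\[\gamma(y_j^{1/p^n})=\zeta_{p^n}^{\chi_j(\gamma)}y_j^{1/p^n},\]
and $\pr$ is $\Gamma$-invariant.

Let $\tilde R\subseteq R^+$ be the normalization of $A$ in the Galois closure of $\Frac R$ over $\Frac A$. Let $G$ be the Galois group and $\Sigma$ the set of $A$-algebra maps $R\to\tilde R$. Using (A2), put
\[T=(R\otimes_AA_\infty)_\perfd,\qquad \tilde T=(\tilde R\otimes_AA_\infty)_\perfd.\]
The group $\Gamma$ acts on both rings, and each $\sigma\in\Sigma$ induces a $\Gamma$-equivariant map $\sigma\colon T\to\tilde T$.

The map $A_\infty\to\tilde T$ is an arc cover. Since $G$ acts transitively on the geometric fibers of $\Spec\tilde R\to\Spec A$, the self-product of this cover is covered by copies of $\tilde T$ indexed by $G$. The sheaf axiom therefore gives $\tilde T^G=A_\infty$. So we have an $A_\infty$-linear, $\Gamma$-equivariant map
\[\Tr\colon T\to A_\infty,\qquad \Tr(\theta)=\sum_{\sigma\in\Sigma}\sigma(\theta).\]

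\begin{proposition}\label{formula}
For every $\omega=h\,\dlog y_1\wedge\dots\wedge\dlog y_d$ in $H^0(Y,\Omega^d_{Y/W})$, there is $\theta\in T$ such that
\[\pr\big(\Tr(\theta r)\big)=d!\,\varpi^d\,\Tr_{R/A}(rh)\qquad\text{for all }r\in R.\]
\end{proposition}

\begin{proof}
By Lemma \ref{vanish}, $[\omega]$ restricts to zero on $\pi^{-1}(Z)$. By (A3), it is the pullback of a class $\beta\in H^d_\arc(X)$. Choose $\theta\in T$ representing $e_T(\beta)\in H^d(\Gamma,T)=T_\Gamma$.

We check the formula after inverting $g$. Let $A'_\infty$ and $A'_\Lambda$ be the $p$-adic completions of $A_\infty[1/g]$ and $A_\Lambda[1/g]$. The ring $A'_\infty$ is perfectoid, and hence so is its finite \'etale extension $T'=R\otimes_AA'_\infty$. We get a $\Gamma$-equivariant map $T\to T'$. It carries $\Tr$ to $\Tr_{R/A}\otimes1$, as both are given by the sum over $\Sigma$.

The map $\Spec T'\to X$ factors through $U$, over which $\pi$ is an isomorphism. So $\beta|_U=[\omega]|_U$, and Lemma \ref{local} gives $e_{T'}(\beta)=\pm d!\,\varpi^dh$ in $T'_\Gamma$. After changing the sign of $\theta$ if necessary, we have
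\[\theta\equiv d!\,\varpi^dh\quad\text{modulo }\sum_{\gamma\in\Gamma}(\gamma-1)T'.\]
For $r\in R$, the map $T'\to A'_\Lambda$ given by $\theta'\mapsto\pr(\Tr(\theta'r))$ is $\Gamma$-invariant. Applying it to this congruence proves the formula in $A'_\Lambda$. Finally, $A_\Lambda\to A'_\Lambda$ is injective, because $g$ is a non-zerodivisor on each $A/p^n$ and $\Lambda$ is flat over $W$.
\end{proof}

\begin{theorem}\label{core}
In Setup \ref{setup}, let $B$ be a perfectoid big \CM\ $R^+$-algebra, and suppose that $0\le s<1-\frac{d}{p-1}$. Then
\[H^0(Y,\Omega^d_{Y/W})\subseteq\tau_B(\omega_R,p^s).\]
\end{theorem}

\begin{proof}
Let $I$ be the top local cohomology module of $A$, so that $H^{d+1}_\m(M)=M\otimes_AI$ for every $R$-module $M$. Let $\omega$, $h$ and $\theta$ be as in Proposition \ref{formula}. Suppose that $\eta\in R\otimes_AI$ and that $p^s\eta$ maps to zero in $B\otimes_AI$. By Lemma \ref{dual} and \eqref{traceform}, we must show that
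\[\langle\omega,\eta\rangle=(\Tr_{R/A}(h\,\cdot)\otimes1)(\eta)\in I\]
is zero. Choose $\lambda\in W[\zeta_{p^\infty}]$ with $s\le v(\lambda)<1-\frac d{p-1}$, and fix an embedding of $\bigcup_nA_n$ in $R^+=A^+$.

Extend each $\sigma\in\Sigma$ to an $A$-automorphism $\hat\sigma$ of $R^+$. Let $B_\sigma$ be $B$ with its $R^+$-algebra structure twisted by $\hat\sigma^{-1}$. This is again a perfectoid big \CM\ $R^+$-algebra. As $\hat\sigma(p^s)$ divides $\lambda$ in $R^+$, the element $\lambda\,\sigma(\eta)$ maps to zero in $B_\sigma\otimes_AI$. By Theorem \ref{known}(b), there is a single perfectoid big \CM\ $R^+$-algebra $B'$ such that $\lambda\,\sigma(\eta)$ maps to zero in $B'\otimes_AI$ for every $\sigma$.

Since $B'$ is perfectoid, the maps from $\tilde R$ and $\bigcup_nA_n$ to $B'$ extend to a map $\tilde T\to B'$. Consider the element
\[\eta'=\lambda\,(\Tr(\theta\,\cdot)\otimes1)(\eta)\in A_\infty\otimes_AI.\]
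Its image in $B'\otimes_AI$ is $\sum_\sigma\sigma(\theta)\,\lambda\,\sigma(\eta)=0$. The ring $B'$ is a big \CM\ algebra over each regular ring $A_n$, so it is faithfully flat over $A_n$ \cite{HH92}. As $I$ is $p$-power torsion, we have $A_\infty\otimes_AI=\varinjlim A_n\otimes_AI$, and so this module injects into $B'\otimes_AI$. Thus $\eta'=0$.

Now apply $\pr\otimes1$. By Proposition \ref{formula},
\[d!\,\lambda\varpi^d\otimes\langle\omega,\eta\rangle=0\quad\text{in }A_\Lambda\otimes_AI=\Lambda\otimes_WI.\]
Our hypothesis forces $d<p-1$, so $d!$ is a unit, and $v(\lambda\varpi^d)<1$ by the choice of $\lambda$. By \eqref{functional}, $\langle\omega,\eta\rangle=0$.
\end{proof}

\section{Test Ideals of Pairs}

In this section we deduce Theorem \ref{introA} from Theorem \ref{core}, and then give its consequences for singularities and thresholds.

Let $X$ be a normal integral scheme, flat, of finite type and of relative dimension $d$ over $W$. Let $\Delta\ge0$ be a $\Q$-divisor with $K_X+\Delta$ $\Q$-Cartier, and let $\fa\neq0$ be an ideal.

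\begin{definition}
A \emph{log resolution over $W$} of $(X,\Delta,\fa)$ is the blowup $\pi\colon Y\to X$ of a nonzero ideal $\fb$ with the following properties: $Y$ is smooth over $W$, the ideal $\fa\cO_Y=\cO_Y(-F)$ is invertible, and some relative snc divisor $E$ contains $F$, the zero set of $\fb\cO_Y$, and the strict transform of $\Delta$ in its support. The \emph{multiplier ideal} is
\[\cJ(X,\Delta,\fa^t)=\pi_*\cO_Y\big(\lceil K_Y-\pi^*(K_X+\Delta)-tF\rceil\big).\]
\end{definition}

The next lemma is a relative version of Kawamata's covering trick \cite[3.19]{EV92}. We arrange for the cover to be tame even if $p$ divides the denominators of the divisor.

\begin{lemma}\label{cover}
Let $X$ be affine, $\pi$ as above, and $x\in X_k$ a closed point. Let $D\ge0$ be a $\Q$-divisor on $Y$ such that $-D$ is semiample and the fractional part of $D$ is supported on $E$. After shrinking $X$ around $x$, there are a finite surjective map $\mu\colon Y'\to Y$ of degree prime to $p$ and a nonzero $b\in H^0(Y',\cO_{Y'})$ such that:
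\begin{enumerate}[label=(\alph*)]
\item $Y'$ is integral and smooth over $W$, and $\mu^{-1}(E)$ lies in a relative snc divisor;
\item $\dv(b)\ge\mu^*D$;
\item $b^{-1}\mu^*\omega$ is a regular form on $Y'$ for every $\omega\in H^0(Y,\Omega^d_{Y/W}(-\lfloor D\rfloor))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first explain how to choose general divisors. Finitely many sections of a very ample line bundle embed $Y$ as a locally closed subscheme of a projective space over $W$. Apply Bertini's theorem to the strata of $E$ in $Y_k$. After an unramified extension of $W$ of degree prime to $p$, which is only needed if $k$ is finite, we find a member $H$ such that $E+H$ is relative snc along $Y_k$. Since $\pi$ is proper, the same holds on all of $Y$ after shrinking $X$. The extension of $W$ gives a finite \'etale cover of $Y$ of degree prime to $p$. We absorb these covers into $\mu$.

Write $\fb\cO_Y=\cO_Y(-C)$, so that $-C$ is ample. Add to $D$ a small positive multiple of $C$, and then much smaller multiples of the components of $E$. We obtain $D_1\ge D$ such that $\lfloor D_1\rfloor=\lfloor D\rfloor$, the divisor $-D_1$ is ample, and all denominators of $D_1$ are prime to $p$. Choose $N\ge2$ prime to $p$ such that $-ND_1$ is integral and very ample, and choose a general $H\in|-ND_1|$. There is a regular function $c$ with $\dv(c)=ND_1+H$. The divisor $D_2=\frac1N\dv(c)$ satisfies $D_2\ge D$ and $\lfloor D_2\rfloor=\lfloor D\rfloor$. Replace $E$ by $E+H=\sum E_j$, which supports the fractional part of $D_2$.

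Choose a line bundle $M$ such that each $M^{N}(-E_j)$ is very ample, and choose general members $H_{j1},\dots,H_{jd}$ of its linear system. Let $Y_1$ be the normalization of the fiber product of the degree $N$ cyclic covers branched along the divisors $E_j+H_{ji}$. For each $j$ we have $E_j\cap H_{j1}\cap\dots\cap H_{jd}=\emptyset$. So at a point of $E_j$, a local equation of some $H_{ji}$ is a unit. It follows that, \'etale locally, $Y_1$ is a disjoint union of covers obtained by adjoining $N$th roots of the equations of all the $E_j$ and $H_{ji}$ through the point. Thus $Y_1$ is smooth over $W$, and each $E_j$ pulls back to $NE_j'$, where $\sum E'_j$ is relative snc.

The pullback of $D_2$ to $Y_1$ is integral. So the normalization of the cover of $Y_1$ given by $b^N=c$ is \'etale over $Y_1$. Its total degree over $Y$ is prime to $p$, and we let $Y'$ be a connected component whose degree is prime to $p$. Then (a) holds, and $\dv(b)=\mu^*D_2$ gives (b).

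For (c), let $\Theta'$ be a prime divisor on $Y'$ lying over $\Theta$ with ramification index $e$, and let $\delta$ be the coefficient of $\Theta$ in $D_2$. The map $\mu$ is \'etale at the generic points of the special fiber, and all other divisors have residue characteristic zero. Hence
\[\operatorname{ord}_{\Theta'}(\mu^*\omega)=e\operatorname{ord}_\Theta(\omega)+e-1\ge e(\lfloor\delta\rfloor+1)-1\ge e\delta=\operatorname{ord}_{\Theta'}(b).\]
The second inequality holds because $e\delta$ is an integer smaller than $e(\lfloor\delta\rfloor+1)$.
\end{proof}

We can now prove the main theorem. It allows us to add a multiple of $\dv(p)$ to the boundary.

\begin{theorem}\label{main}
Suppose that $(X,\Delta,\fa)$ has a log resolution over $W$ and that $p\ge d+2$. Let $x\in X_k$ be a closed point, $R=\widehat\cO_{X,x}$, and $B$ a perfectoid big \CM\ $R^+$-algebra. Then for all $t\ge0$ and $0\le s<1-\frac d{p-1}$,
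\[\tau_B(R,\Delta+s\dv(p),\fa^t)=\cJ(X,\Delta,\fa^t)R.\]
\end{theorem}

\begin{proof}
We may assume that $X$ is affine, $K_X\ge0$, and $m(K_X+\Delta)=\dv(f)$. Put $D=\pi^*(K_X+\Delta)+tF$. This divisor satisfies the hypotheses of Lemma \ref{cover}, and the multiplier ideal is
\[J=H^0(Y,\Omega^d_{Y/W}(-\lfloor D\rfloor)).\]
Let $Y_R=Y\times_X\Spec R$. For a finite normal extension $S\subseteq R^+$ of $R$, let $Y_S$ be the normalization of $Y_R$ in $\Frac S$. Let $R^+(D)$ be the set of $b\in R^+$ such that $\dv(b)$ is at least the pullback of $D$ on $Y_S$, for some such $S$ containing $b$. These are exactly the elements $f^{1/m}a$ of Definition \ref{pairs}. So the test ideal in the statement is
\[\sum_{b\in R^+(D)}\tau_B(\omega_R,p^sb).\]

The containment of this sum in $JR$ is known \cite{MS21,BMP23}, and we recall the argument. Let $b\in R^+(D)$. Multiplication by $b$ maps $\cO_{Y_R}(\lfloor D\rfloor)$ to the pushforward of $\cO_{Y_S}$. By Theorem \ref{known}(a), the map $b\colon R\to B$ factors through $R\Gamma(Y_R,\cO(\lfloor D\rfloor))$. By Grothendieck and local duality, the Matlis dual of
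\[H^{d+1}_\m(R)\to H^{d+1}_\m\big(R\Gamma(Y_R,\cO(\lfloor D\rfloor))\big)\]
is the inclusion $JR\subseteq\omega_R$. Hence $\tau_B(\omega_R,p^sb)\subseteq\tau_B(\omega_R,b)\subseteq JR$.

For the reverse containment, take $\mu\colon Y'\to Y$ and $b$ as in Lemma \ref{cover}. Let $X'=\Spec H^0(Y',\cO_{Y'})$, which is normal and finite over $X$. The map $Y'\to X'$ is proper and birational. It is an isomorphism away from the preimage of $V(\fb)$, and the preimage of $V(\fb)$ in $Y'$ lies in a relative snc divisor. So Setup \ref{setup} holds for $Y'\to X'$.

The degrees over $R$ of the rings $\widehat\cO_{X',x'}$, for $x'$ over $x$, add up to $\deg\mu$. So one of these rings, say $R'$, has degree prime to $p$. Embed $R'$ in $R^+$. Then $B$ is a perfectoid big \CM\ $(R')^+$-algebra, and $b\in R^+(D)$ by Lemma \ref{cover}(b).

Let $\omega\in J$. By Lemma \ref{cover}(c) and Theorem \ref{core}, there is $\phi\in\Hom_{R'}(B,\omega_{R'})$ with $\phi(p^s)=b^{-1}\mu^*\omega$. Since $b\in R'$, we have $\phi(p^sb)=\mu^*\omega$. Composing $\phi$ with the trace $\omega_{R'}\to\omega_R$ gives an $R$-linear map $B\to\omega_R$ sending $p^sb$ to $[R':R]\,\omega$. This degree is a unit in $R$, so $\omega\in\tau_B(\omega_R,p^sb)$.
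\end{proof}

\begin{corollary}\label{almostall}
Let $X$ be a normal integral scheme, flat and of finite type over $\Z$, and let $\Delta$ and $\fa$ be as above. There is $N\ge1$ with the following property. For every closed point $x$ whose residue characteristic does not divide $N$, every $t\ge0$, and every perfectoid big \CM\ $R^+$-algebra $B$, where $R=\widehat\cO_{X,x}$, we have
\[\tau_B(R,\Delta,\fa^t)=\cJ(X,\Delta,\fa^t)R.\]
Here the multiplier ideal is computed on a log resolution over $\Z[1/N]$.
\end{corollary}

\begin{proof}
By Hironaka's theorem, the generic fiber has a log resolution given by blowing up an ideal. It spreads out to a log resolution over $\Z[1/N]$ for some $N$, and we may take $N$ divisible by $(d+1)!$, where $d=\dim X_\Q$. These choices do not involve $t$. For $p\nmid N$, base change to $\Z_p$ preserves normality, the resolution, the multiplier ideals, and the completed local rings at closed points of characteristic $p$. Now apply Theorem \ref{main}.
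\end{proof}

\begin{corollary}\label{klt}
In the setting of Theorem \ref{main} or Corollary \ref{almostall}, suppose that $\Delta=0$. Then $\tau_B(R)=\cJ(X)R$. The closure $\cl_B$ is trivial on all submodules of all $R$-modules if and only if the generic fiber of $X$ is klt at every point specializing to $x$.
\end{corollary}

\begin{proof}
The first statement follows from Remark \ref{traceideal}. The ideal $\cJ(X)$ is trivial at $x$ if and only if every component of $E$ whose image contains $x$ has discrepancy greater than $-1$. All components of $E$ meet the generic fiber, so this is the stated condition.
\end{proof}

For a complete regular local ring $R$, the \emph{plus-pure threshold} of $f\in\m$ is the supremum of the $t$ with $f^t\notin\m R^+$ \cite{CPQ25}. Equivalently, it is the supremum of the $t$ for which $\tau_{\widehat{R^+}}(R,0,f^t)=R$.

\begin{corollary}\label{ppt}
Let $f\in\Z[x_1,\dots,x_d]$ be nonzero with $f(0)=0$. For all but finitely many $p$, the plus-pure threshold of $f$ in $\Z_p[[x_1,\dots,x_d]]$ equals the log canonical threshold of $f$ at the origin of $\mathbb C^d$.
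\end{corollary}

\begin{proof}
By Corollary \ref{almostall}, the plus-pure threshold is given by the usual formula for the log canonical threshold, applied to those components of $E$ whose image contains $(p,x_1,\dots,x_d)$. For all but finitely many $p$, these are the components whose image contains the origin of the generic fiber.
\end{proof}

\section{Du Bois Singularities}

In this section we apply the classes $[\omega]$ in all degrees to study Du Bois singularities.

Let $R$ be a Noetherian ring with $p$ in its Jacobson radical, and let $R_\perfd$ be the derived limit of all perfectoid $R$-algebras. Following \cite{BMP24b}, $R$ is \emph{perfectoid pure} if it is a pure subring of a perfectoid ring. It is \emph{lim-perfectoid pure} if $R\to R_\perfd$ is pure in $D(R)$, which holds in particular if this map has a left inverse. The two conditions are equivalent for local complete intersections \cite{BMP24b}.

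Let $Y_\bullet$ be a diagram, indexed by a finite poset, of smooth separated $W$-schemes of finite type and of relative dimension at most $d$. We use sheaves on the diagram of special fibers, with the Zariski topology. Let $\cA$ be the $p$-adic completion of $\cO_{Y_\bullet}\otimes_W\Lambda$. Let $\nu$ be the projection from the diagram of arc topoi, and put $\cK=R\nu_*\bO$. On each member of the diagram, $\cK$ is the complex of sheaves $U\mapsto R\Gamma_\arc(U)$.

\begin{proposition}\label{retract}
Suppose that $p>d$, and put $c=(d+1)^2+1$. There is a map $\cK\to\cA$ in $D(\cA)$ whose composition with the natural map $\cA\to\cK$ is multiplication by $\varpi^c$.
\end{proposition}

\begin{proof}
The affine functions on the torsor of lifts $\mathcal L_Y$ form an extension
\[0\to\bO\to\mathcal E\to\Omega^1_{Y/W}\otimes\bO\to0.\]
It is functorial in $Y$, so it defines an extension on the diagram, and hence a map $\Omega^1\otimes\bO[-1]\to\bO$. Take its $i$th tensor power and compose with the antisymmetrization $\Omega^i\to(\Omega^1)^{\otimes i}$. By adjunction we obtain
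\[\phi\colon\bigoplus_{i=0}^d\Omega^i\otimes\cA[-i]\to\cK.\]
This is the natural map when $i=0$, and it induces $\omega\mapsto\pm[\omega]$ on cohomology. Let $Q$ be its cone.

We compute the cohomology of $Q$ on an affine open $U$ with \'etale coordinates $y_1,\dots,y_n$ that are units. Such opens form a basis along the special fiber. Let $P$ be the $p$-adic completion of $\cO(U_\infty)\otimes_W\Lambda$, a perfectoid ring with an action of $\Gamma=\Z^n$.

The kernel of $e_P\colon H^i_\arc(U)\to H^i(\Gamma,P)$ is killed by $\m_\Lambda$. This is the standard almost comparison with the generic fiber. Indeed, the $j$th term of the \v{C}ech nerve of the cover $P$ maps to the ring of continuous functions $(\Z_p^n)^j\to P$, by a completed colimit of finite maps that become isomorphisms after inverting $p$. By \cite[Corollary 8.12]{BS22}, the induced map on arc cohomology has a cone that is a complex of $\Lambda/\m_\Lambda$-modules. Moreover, the continuous cohomology of $\Z_p^n$ on $P$ is the cohomology of $\Gamma$ \cite[Lemma 7.3]{BMS18}.

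Decompose $P$ according to the monomials $y^\alpha$. For $\alpha\ne0$, some generator of $\Gamma$ acts on $y^\alpha$ by a $p$-power root of unity $\zeta\ne1$, and $\zeta-1$ divides $\varpi$. So $\varpi$ is null-homotopic on the corresponding Koszul complex. Therefore
\[H^i(\Gamma,P)=\Big(\bigoplus_{j_1<\dots<j_i}\cA(U)\,\chi_{j_1}\cup\dots\cup\chi_{j_i}\Big)\oplus M^i,\qquad \varpi M^i=0,\]
and this group is zero for $i>n$. By Lemma \ref{local}, $e_P\circ\phi$ is injective in degree $i$, and its image is $\varpi^i$ times the first summand. It follows that $\mathcal H^i(Q)$ is zero for $i<0$, is killed by $\varpi^{d+1}$ for $0\le i\le d$, and is killed by $\m_\Lambda$ for $i>d$.

The ideal $\m_\Lambda$ is flat and idempotent, so $\m_\Lambda\otimes_\Lambda\tau_{>d}Q=0$. Multiplication by $\varpi$ on $\tau_{>d}Q$ factors through this complex, and hence is zero. Using the truncation triangles, we conclude that $\varpi^c$ is zero on $Q$ in $D(\cA)$. So there is a map $\rho$ with $\rho\circ\phi=\varpi^c$. The component of $\rho$ with $i=0$ is the required map.
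\end{proof}

\begin{theorem}\label{dubois}
Let $R$ be a finitely generated flat $\Z$-algebra such that $R\otimes\Q$ is Du Bois. For all but finitely many $p$, the map $\hat R\to\hat R_\perfd$ has a left inverse in $D(\hat R)$, where $\hat R$ is the $p$-adic completion. In particular, $\hat R$ is lim-perfectoid pure.
\end{theorem}

\begin{proof}
Choose $d\ge\dim R\otimes\Q$, and choose a cubical hyperresolution of $\Spec R\otimes\Q$ \cite{GNPP88}. This is a finite diagram of smooth $\Q$-schemes of dimension at most $d$, proper over $R\otimes\Q$. The Du Bois condition says that $R\otimes\Q$ maps isomorphically to the derived global sections of its structure sheaf.

Spread the diagram out to smooth $\Z[1/N]$-schemes $Y_\bullet$ that are proper over $R[1/N]$. The cone of $R[1/N]\to R\Gamma(Y_\bullet,\cO)$ is bounded, with finitely generated cohomology that is torsion over $\Z$. So it vanishes after enlarging $N$.

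Let $p\nmid N$ with $p-1>c$, and base change to $W=\Z_p$. Then $R\Gamma(Y_\bullet,\cA)$ is the $p$-adic completion $R_\Lambda$ of $R\otimes\Lambda$. By functoriality and Proposition \ref{retract}, we have maps in $D(\hat R)$
\[\hat R\to\hat R_\perfd\to R\Gamma(Y_\bullet,\cK)\to R_\Lambda\]
whose composition sends $r$ to $r\otimes\varpi^c$. As $v(\varpi^c)<1$, \eqref{functional} gives an $\hat R$-linear map $R_\Lambda\to\hat R$ sending $1\otimes\varpi^c$ to $1$.
\end{proof}

\begin{corollary}\label{lci}
Let $R$ be a finitely generated flat $\Z$-algebra such that $R\otimes\Q$ is a local complete intersection that is Du Bois, for example log canonical. Then the $p$-adic completion of $R$ is perfectoid pure for all but finitely many $p$.
\end{corollary}

\begin{proof}
Log canonical singularities are Du Bois \cite{KK10}. The ring $R[1/N]$ is a local complete intersection for some $N$, and then so is $\hat R$ for $p\nmid N$. The result follows from Theorem \ref{dubois} and the equivalence recalled above.
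\end{proof}

\section{Examples}

In this section we use our results to compute test ideals. Throughout, $B$ is any perfectoid big \CM\ $R^+$-algebra.

\begin{example}
Let $R=\Z_p[[x,y]]$ and $f=x^2+y^3$, with $p\ge5$. The usual three blowups give a log resolution over $\Z_p$. By Theorem \ref{main},
\[\tau_B(R,0,f^t)=\begin{cases}R&0\le t<5/6,\\(x,y)&5/6\le t<1.\end{cases}\]
So the plus-pure threshold is $5/6$ for every $p\ge5$. By contrast, the F-pure threshold is $\frac56-\frac1{6p}$ when $p\equiv5\bmod6$.
\end{example}

\begin{example}
Let $R=W[[x_1,\dots,x_n]]$ with $n\ge2$ and $p\ge n+2$. Let $f$ be a form of degree $e$ that defines a smooth projective hypersurface over $W$. Blowing up $(x_1,\dots,x_n)$ gives a log resolution over $W$. For $0\le t<1$ and $0\le s<1-\frac n{p-1}$, we get
\[\tau_B(R,s\dv(p),f^t)=(x_1,\dots,x_n)^{\max\{0,\lfloor te\rfloor-n+1\}}.\]
The answer does not depend on how Frobenius acts on the cohomology of the special fiber. For $e=n$, it says that $p^sf^t\notin\m R^+$ in this range. Compare \cite{Yos26}, which treats the Calabi-Yau and Fano cases for slightly smaller primes.
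\end{example}

\begin{example}
Let $V$ be a connected smooth projective $W$-scheme of relative dimension $n$ with $-K_V$ ample, and suppose that $p\ge n+3$. Let $R$ be the completion of $\bigoplus_{i\ge0}H^0(V,-iK_V)$ at its homogeneous maximal ideal. The total space of the canonical bundle of $V$ is a log resolution of the cone over $W$, and its exceptional divisor has discrepancy zero. By Corollary \ref{klt}, $\cl_B$ is trivial. In particular, $R$ is a direct summand of each of its finite extensions. We do not need to assume that $V_k$ is F-split.
\end{example}

\begin{example}
Let $C$ be a curve of genus two over $\Q$, and let $R$ be a model over $\Z$ of the ring $\bigoplus_{i\ge0}H^0(C,2iK_C)$. This ring is Du Bois, since $H^1(C,2iK_C)=0$ for $i\ge1$. It is $\Q$-Gorenstein of index two, and it is not log canonical. By Theorem \ref{dubois}, $\hat R$ is lim-perfectoid pure for all large $p$. But normal $\Q$-Gorenstein perfectoid pure rings of index prime to $p$ are log canonical \cite{BMP24b}. So $\hat R$ is not perfectoid pure for large $p$, and the two notions are different in general.
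\end{example}

This example shows that the complete intersection hypothesis cannot be dropped from Corollary \ref{lci} for Du Bois singularities. It leaves the log canonical case open.

\begin{question}\label{qlc}
Is every log canonical singularity perfectoid pure at all but finitely many primes?
\end{question}

\begin{thebibliography}{BMP+24b}

\bibitem[AGT16]{AGT16} A.~Abbes, M.~Gros, and T.~Tsuji, \emph{The $p$-adic Simpson correspondence}, Ann. of Math. Stud. 193, Princeton Univ. Press, 2016.

\bibitem[Bha20]{Bha20} B.~Bhatt, \emph{Cohen-Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[BMP+23]{BMP23} B.~Bhatt, L.~Ma, Z.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron, and J.~Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. IH\'ES 138 (2023).

\bibitem[BMP+24a]{BMP24a} B.~Bhatt, L.~Ma, Z.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron, and J.~Witaszek, \emph{Test ideals in mixed characteristic: a unified theory up to perturbation}, arXiv:2401.00615.

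\bibitem[BMP+24b]{BMP24b} B.~Bhatt, L.~Ma, Z.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron, and J.~Witaszek, \emph{Perfectoid pure singularities}, arXiv:2409.17965.

\bibitem[BMS18]{BMS18} B.~Bhatt, M.~Morrow, and P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem[BS22]{BS22} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022).

\bibitem[BST17]{BST17} B.~Bhatt, K.~Schwede, and S.~Takagi, \emph{The weak ordinarity conjecture and $F$-singularities}, Adv. Stud. Pure Math. 74 (2017).

\bibitem[CFM+26]{CFM26} H.~Cai, A.~Fayolle, L.~Ma, K.~Schwede, I.~Smirnov, K.~Tucker, and J.~Waldron, \emph{Perfectoid pure and signature pairs}, arXiv:2610.22059.

\bibitem[CLM+22]{CLM22} H.~Cai, S.~Lee, L.~Ma, K.~Schwede, and K.~Tucker, \emph{Perfectoid signature, perfectoid Hilbert-Kunz multiplicity, and an application to local fundamental groups}, arXiv:2209.04046.

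\bibitem[CPQ+25]{CPQ25} H.~Cai, S.~Pande, E.~Quinlan-Gallego, K.~Schwede, and K.~Tucker, \emph{Plus-pure thresholds of some cusp-like singularities in mixed characteristic}, preprint, 2025.

\bibitem[DI87]{DI87} P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).

\bibitem[Die07]{Die07} G.~D.~Dietz, \emph{Big Cohen-Macaulay algebras and seeds}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem[EV92]{EV92} H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar 20, Birkh\"auser, 1992.

\bibitem[Fal88]{Fal88} G.~Faltings, \emph{$p$-adic Hodge theory}, J. Amer. Math. Soc. 1 (1988).

\bibitem[GNPP88]{GNPP88} F.~Guill\'en, V.~Navarro Aznar, P.~Pascual Gainza, and F.~Puerta, \emph{Hyperr\'esolutions cubiques et descente cohomologique}, Lecture Notes in Math. 1335, Springer, 1988.

\bibitem[HY03]{HY03} N.~Hara and K.~Yoshida, \emph{A generalization of tight closure and multiplier ideals}, Trans. Amer. Math. Soc. 355 (2003).

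\bibitem[HH90]{HH90} M.~Hochster and C.~Huneke, \emph{Tight closure, invariant theory, and the Brian\c{c}on-Skoda theorem}, J. Amer. Math. Soc. 3 (1990).

\bibitem[HH92]{HH92} M.~Hochster and C.~Huneke, \emph{Infinite integral extensions and big Cohen-Macaulay algebras}, Ann. of Math. 135 (1992).

\bibitem[KK10]{KK10} J.~Koll\'ar and S.~J.~Kov\'acs, \emph{Log canonical singularities are Du Bois}, J. Amer. Math. Soc. 23 (2010).

\bibitem[MS21]{MS21} L.~Ma and K.~Schwede, \emph{Singularities in mixed characteristic via perfectoid big Cohen-Macaulay algebras}, Duke Math. J. 170 (2021).

\bibitem[Mus12]{Mus12} M.~Musta\c{t}\u{a}, \emph{Ordinary varieties and the comparison between multiplier ideals and test ideals II}, Proc. Amer. Math. Soc. 140 (2012).

\bibitem[MSr11]{MSr11} M.~Musta\c{t}\u{a} and V.~Srinivas, \emph{Ordinary varieties and the comparison between multiplier ideals and test ideals}, Nagoya Math. J. 204 (2011).

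\bibitem[PR21]{PR21} F.~P\'erez and R.~R.G., \emph{Characteristic-free test ideals}, Trans. Amer. Math. Soc. Ser. B 8 (2021); arXiv:1907.02150.

\bibitem[Tak04]{Tak04} S.~Takagi, \emph{An interpretation of multiplier ideals via tight closure}, J. Algebraic Geom. 13 (2004).

\bibitem[TY26]{TY26} T.~Takamatsu and S.~Yoshikawa, \emph{Perfectoid pure thresholds of lifts of rational double points}, arXiv:2603.24926.

\bibitem[Yam26]{Yam26} T.~Yamaguchi, \emph{BCM-regularity of diagonal hypersurfaces and plus-pure thresholds in mixed characteristic}, arXiv:2605.22419.

\bibitem[Yos25a]{Yos25a} S.~Yoshikawa, \emph{Computation method for perfectoid purity and perfectoid BCM-regularity}, preprint, 2025.

\bibitem[Yos25b]{Yos25b} S.~Yoshikawa, \emph{A criterion for perfectoid purity and the rationality of thresholds}, preprint, 2025.

\bibitem[Yos26]{Yos26} S.~Yoshikawa, \emph{Perfectoid splitting and global $+$-regularity for smooth hypersurfaces}, preprint, 2026.

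\end{thebibliography}

\end{document}
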